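\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{example}[equation]{Example}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ZZ}{{\mathcal Z}}
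\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\ba}{{\bf a}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\proof}{\noindent{\bf Proof\ \ }}
\newcommand{\qed}{\hfill $\Box$}

\title{Quasifinite Modules over Graded Lie Algebras\\ of Finite Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent
{\bf Abstract.} We describe the graded-simple quasifinite modules over an arbitrary finitely generated $\Z$-graded Lie algebra of polynomial growth. Such a module is a highest weight module, a lowest weight module, or a module with periodic multiplicities (up to finitely many exceptions) on which the algebra acts by matrix differential operators on the circle. Thus the trichotomy conjectured by Kac and proved by Mathieu for the Virasoro algebra holds for all these algebras. The proof uses a Clifford theory for ideals and the theory of polynomial identities. As an application, we obtain the same result for all multiloop algebras and map algebras built on such Lie algebras.
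\end{small}

\setcounter{section}{-1}
\section{Introduction}

In two papers of 1992, O.~Mathieu settled two conjectures of V.~Kac. He classified the graded-simple Lie algebras of finite growth \cite{M2}. He also proved that a simple Virasoro module with finite-dimensional weight spaces is a highest weight module, a lowest weight module, or a subquotient of a module of tensor densities \cite{M1} (see \cite{K} for the conjecture).

The second theorem has since been extended one family of algebras at a time. Examples are the twisted Heisenberg--Virasoro algebra \cite{LZ}, the loop and map Virasoro algebras \cite{GLZ,Sa}, a class of map (super)algebras related to the Virasoro algebra \cite{CLW}, and recently the loop mirror Heisenberg--Virasoro algebra \cite{CDS}. For affine Lie algebras there are parallel results, with loop modules in place of tensor densities \cite{C,CP1,CP2,P}. These proofs work with a given Virasoro subalgebra or a given root system.

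To describe the general problem, call a $\Z$-graded space $V=\bigoplus_kV_k$ {\em quasifinite} if every $V_k$ is finite-dimensional. It has {\em finite growth} if $\dim V_k$ is bounded by a polynomial in $|k|$. It is {\em bounded above} if $V_k=0$ for $k\gg0$, {\em bounded below} if $V_k=0$ for $k\ll0$, and {\em two-sided} if it is neither.

Y.~Billig and M.~Lau \cite{BL} used thin coverings to turn ungraded simple modules into graded-simple ones. Their modules for multiloop algebras start from a quasifinite graded-simple module over an arbitrary graded Lie algebra $\g$. One would like to know what all these modules are. Those bounded above or below are the familiar highest and lowest weight modules, determined by finite-dimensional simple $\g_0$-modules. The problem is to find the two-sided ones. Thin coverings of finite-dimensional modules give some of them, and tensor densities give others.

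We solve this problem for {\em every} finitely generated $\Z$-graded Lie algebra $\g$ of finite growth. Let $R=\C[s^{\pm1}]$, where $s$ has positive degree. Theorem \ref{main} says that a two-sided graded-simple quasifinite $\g$-module has one of the following forms, with $F$ a finite-dimensional graded space:

\smallskip

(i)\quad\ $R\ot F$, with $\g$ acting by matrix differential operators;

(ii)\quad $(R/\C)\ot F$, with $\g$ acting through $\Der R\oplus\mathfrak{gl}(F)$.

\smallskip

\noindent
In particular, its multiplicities are uniformly bounded. If the image of $\g$ is itself two-sided, the operators have order at most one. The module is then obtained from a finite-dimensional simple module by a construction that combines thin coverings with tensor densities (Corollary \ref{tensor}). We do not assume that $\g$ is perfect, or that it has a Virasoro subalgebra, a root system, or an inner grading.

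Theorem \ref{multiloop} extends the result to Lie algebras over an arbitrary commutative algebra $A$, whose graded components may be infinite-dimensional. It covers $\g\ot A$ and all twisted multiloop algebras of $\g$.

The proof is a reduction to the theorems of Mathieu and of Chari and Pressley, which we use and do not reprove. In Section \ref{normal} we show that an infinite-dimensional ideal acting with a polynomial identity produces the ring $R$. In Section \ref{commuting} we obtain polynomial identities from growth: two commuting algebras that move a simple module in opposite directions either make it periodic or grow exponentially. Section \ref{onesided} applies this to ideals that are bounded on one side, where no classification is available. The remaining minimal ideals are treated in Section \ref{classification}.

\medskip

\noindent
{\bf Note:} The ground field is $\C$, and ``graded'' means $\Z$-graded. Unless we say otherwise, submodules, subalgebras and ideals are graded, ``simple'' means graded-simple, and associative algebras are unital. We write $\End V$ for the span of the homogeneous linear operators on $V$. The symbols $V_{[a,b]}$, $V_{\leq a}$, and so on denote sums of graded components, and $\g_\pm=\bigoplus_{\pm j>0}\g_j$. Every statement has a mirror image, obtained by reversing the gradings, which we use freely.

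\section{Normal Subalgebras}\label{normal}

Let $V$ be a simple quasifinite module over a graded associative algebra $\B$. By Schur's Lemma, the graded algebra $\End_\B V$ is either $\C$ or $\C[s^{\pm1}]$ with $\deg s>0$. We will also use the Quasifinite Density Theorem \cite[Thm.~A.2]{BL}: if $V^{(1)},\ldots,V^{(n)}$ are simple quasifinite $\B$-modules with no degree-preserving isomorphisms between them, then the map
$$\B_j\longrightarrow\bigoplus_i\Hom_\C\big(V^{(i)}_k,V^{(i)}_{k+j}\big)$$
is onto for all $j,k$.

Throughout this section, $V$ is a two-sided quasifinite space, and $\g\subseteq\End V$ is a Lie subalgebra for which $V$ is simple. No finiteness is required of $\g$. A graded subspace $X\subseteq\End V$ is {\em normal} if $[\g,X]\subseteq X$. In that case $XV$ and $V^X=\{v\ |\ Xv=0\}$ are submodules, so
\begin{equation}\label{XV}
XV=V\quad\hbox{and}\quad V^X=0\qquad\hbox{whenever }X\neq0.
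\end{equation}
We write $\langle X\rangle$ for the associative algebra generated by $X$. It is normal if $X$ is.

\begin{lemma}\label{bij}
Let $z\in\End V$ be homogeneous, and suppose that each element of $\g$ is killed by a power of $\ad z$.

(i)\ \ The operator $z$ is either locally nilpotent or bijective.

(ii)\ If $[x,z]=1$ for some homogeneous $x\in\End V$, then $\deg z\neq0$ and $z$ is bijective.
\end{lemma}
\proof
The binomial formulas for moving $z^n$ past an element of $\g$ show that $T=\bigcup_n\ker z^n$ and $D=\bigcap_nz^nV$ are submodules. We may assume that $j=\deg z\geq0$.

(i) If $z$ is not locally nilpotent, then $T=0$, so $z$ is injective. This settles the case $j=0$. Let $j>0$. Since $V$ is not bounded below, there is a $k$ such that $V_{k-nj}\neq0$ for infinitely many $n\geq0$. The spaces $z^nV_{k-nj}$ then form a decreasing chain of nonzero subspaces of $V_k$. Thus $D\neq0$, and so $D=V$.

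(ii) Taking a trace on $V_k$ shows that $j\neq0$. Suppose $z$ is locally nilpotent. If $z^nv=0$, then $z^{n-1}(zxv+nv)=0$, so $v\in zV$ by induction on $n$. Hence $z$ is onto, and $\dim V_k\geq\dim V_{k+j}$ for all $k$. As $V$ is not bounded above, there is a $k$ for which $\dim V_{k+nj}$ is a nonzero constant for $n\geq0$. Then no power of $z$ kills $V_k$, a contradiction.\qed

\begin{lemma}\label{nil}
Let $\A$ be a normal associative subalgebra of $\End V$, and let $N$ be a normal ideal of $\A$. Suppose that for each finite set $S$ of homogeneous elements of $N$ and each $k$, some power of the ideal $\A S\A$ kills $V_k$. Then $N=0$.
\end{lemma}
\proof
Assume $N\neq0$, and fix $k$ with $V_k\neq0$. The space $\langle\g\rangle N$ is a nonzero ideal of the algebra $\langle\g\rangle\A$. By density and (\ref{XV}), its component of degree zero maps onto $\End_\C V_k$. This component is spanned by elements $yu$, where $y=x_1\cdots x_\ell$, and $x_i\in\g$ and $u\in N$ are homogeneous.

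Move all the $x_i$ in $(yu)^n$ to the left. The result is a linear combination of terms $y'u_1\cdots u_n$, where $u_i$ is obtained from $u$ by $a_i$ applications of the operators $\ad x_1,\ldots,\ad x_\ell$, and $\sum a_i\leq n\ell$. At least $n/2$ of the $a_i$ are at most $2\ell$. The corresponding $u_i$ lie in a finite set $S\subseteq N$ that does not depend on $n$. Hence $yu$ is nilpotent on $V_k$. But $\End_\C V_k$ is not spanned by operators of trace zero.\qed

\bigskip

We say that $V$ is of {\em tensor type} if there is a bijective homogeneous operator $s$ of positive degree such that $\C[s^{\pm1}]$ is normal.

\begin{lemma}\label{comm}
Let $\ZZ$ be a normal commutative subalgebra of $\End V$. Then every nonzero homogeneous element of $\ZZ$ is bijective. If $\ZZ\neq\C$, then $V$ is of tensor type.
\end{lemma}
\proof
Lemma \ref{bij} applies to every homogeneous $z\in\ZZ$, since $(\ad z)^2\g=0$. The locally nilpotent homogeneous elements span an ideal $N$ of $\ZZ$. Let $z\in N$ and $x\in\g$ be homogeneous. If $z'=[x,z]$ were bijective, then $[z'^{-1}x,z]=1$, contrary to Lemma \ref{bij}(ii). Thus $N$ is normal, and $N=0$ by Lemma \ref{nil}. This proves the first claim.

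Now adjoin to $\ZZ$ the inverses of its nonzero homogeneous elements. The resulting algebra is commutative and normal, and its nonzero homogeneous elements are invertible in it. An element of degree zero has an eigenvalue, so it is a scalar. Hence this algebra is $\C$ or $\C[s^{\pm1}]$.\qed

\bigskip

Recall that a {\em PI algebra} is an algebra satisfying a polynomial identity. If $z$ is bijective of nonzero degree, then $V$ is a free $\C[z^{\pm1}]$-module of finite rank, so the operators commuting with $z$ form a PI algebra. The next proposition goes in the opposite direction.

\begin{proposition}\label{PI}
Let $\A$ be a normal associative subalgebra of $\End V$. Suppose that $\A$ acts through a PI algebra on some nonzero $\A$-submodule of $V$. Then either $\A$ is a finite-dimensional matrix algebra, or the centre of $\A$ is larger than $\C$ and $V$ is of tensor type.
\end{proposition}
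\proof
Let $f$ be a multilinear identity that holds on the given submodule. The values of $f$ on $\A$ span a normal subspace $X$ with $V^X\neq0$. Thus $X=0$, and $\A$ is a PI algebra.

Let $J$ be an ideal of $\A$ with $J^n=0$, and let $x\in\g$ be homogeneous. For $a_1,\ldots,a_n\in J$,
$$0=(\ad x)^n(a_1\cdots a_n)\equiv n!\,[x,a_1]\cdots[x,a_n]\pmod J.$$
Hence the ideal $J+[x,J]$ is again nilpotent. The sum of the nilpotent graded ideals is therefore normal, and it is zero by Lemma \ref{nil}. Passing to leading terms, we see that $\A$ has no nonzero nilpotent ideals at all.

By Rowen's theorem \cite{R}, every nonzero ideal (graded or not) of a semiprime PI algebra meets the centre. If the centre is $\C$, then $\A$ is simple as an ungraded algebra, so it is a matrix algebra by Kaplansky's theorem. Otherwise Lemma \ref{comm} applies to the centre, which is graded and normal.\qed

\section{Commuting Algebras}\label{commuting}

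The following theorem is our main source of polynomial identities. Its proof starts from the classical device of taking an element of least rank in an irreducible semigroup of matrices.

\begin{theorem}\label{period}
Let $\A$ and $\CC$ be commuting subalgebras of $\End V$, and suppose that $V$ is a simple quasifinite $\A\CC$-module. Assume that $\CC=\C\oplus\CC_{<0}$ with $\CC_{<0}\neq0$, and that $\dim\CC_{-j}$ grows subexponentially. Then the $\A\CC$-module $V$ has an automorphism of nonzero degree. In particular, $\A$ is a PI algebra.
\end{theorem}
\proof
Fix $k$ with $V_k\neq0$. A {\em pair of length} $j\geq0$ is an element $(u,w)$ of $\A_j\times\CC_{-j}$. The products $uw$ span $(\A\CC)_0$. The operators $uw|_{V_k}$ for pairs of positive length form a semigroup $\cS$. Since $\A\CC_{<0}$ is a nonzero ideal, $\cS$ spans $\End_\C V_k$ by density.

Take a nonzero element of $\cS$ of least rank, and multiply it by an element of $\cS$ so that the product has nonzero trace. This gives a pair $(u_0,w_0)$ of length $p>0$ such that $e=u_0w_0$ has least rank on $V_k$ and is not nilpotent there. Then $e$ is bijective on $X=eV_k$. For a pair of length $j$, put
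$$\Phi_j(u,w)=euw|_X\in\End_\C X.$$
Since $euwe|_{V_k}\in\cS$, each value of the bilinear map $\Phi_j$ is zero or invertible. A complex vector space of matrices whose nonzero elements are invertible has dimension at most one. So each of the linear maps $\Phi_j(u,\cdot)$ and $\Phi_j(\cdot,w)$ has rank at most one.

Suppose that two nonzero maps $\Phi_j(u_1,\cdot)$ and $\Phi_j(u_2,\cdot)$ have different kernels. Then there are $w_1,w_2\in\CC_{-j}$ such that $\Phi_j(u_a,w_b)$ is invertible for $a=b$ and zero for $a\neq b$. For sequences $(a_i)$ and $(b_i)$ in $\{1,2\}^n$, the product
$$(u_0u_{a_1}\cdots u_0u_{a_n})(w_0w_{b_1}\cdots w_0w_{b_n})$$
acts on $X$ as $\prod_i\Phi_j(u_{a_i},w_{b_i})$. This is nonzero exactly when the two sequences agree. Hence $\dim\CC_{-n(j+p)}\geq2^n$ for all $n$, contrary to hypothesis. We conclude that
\begin{equation}\label{rankone}
\Phi_j(u,w)=\alpha_j(u)\gamma_j(w)\,g_j
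\end{equation}
for linear forms $\alpha_j,\gamma_j$ and an invertible operator $g_j$ on $X$.

Next, $\Phi_j(u,w)\Phi_{j'}(u',w')=\Phi_{j+j'+p}(uu_0u',ww_0w')$. Thus the integers $j+p$ with $\Phi_j\neq0$ form a semigroup, and $j+p\mapsto g_j$ is a homomorphism from it to ${\rm PGL}(X)$. It extends to the subgroup of $\Z$ generated by this semigroup, which is cyclic. So all values of the $\Phi_j$ are multiples of powers of one operator. As they span $\End_\C X$, we get $\dim X=1$.

After rescaling $u_0$, we may write $e|_{V_k}=\varphi(\cdot)v$, where $v\in V_k$, $\varphi\in V_k^*$ and $\varphi(v)=1$. Then $\Phi_j(u,w)$ is the scalar $\psi(u,w)=\varphi(uwv)$. By (\ref{rankone}), any two pairs of the same length satisfy
\begin{equation}\label{exchange}
\psi(u,w)\psi(u',w')=\psi(u,w')\psi(u',w).
\end{equation}
Since $ev=v$ and $\varphi e=\varphi$, we also have
\begin{equation}\label{pad}
\psi(u_0u,w_0w)=\psi(uu_0,ww_0)=\psi(u,w).
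\end{equation}

Fix a pair $(u,w)$ of length $j$, and let $c_n=\psi(uu_0^n,w_0^nw)$. We claim that $c_p=c_0$. Apply (\ref{exchange}) to the pairs $(uu_0^{n+1},w_0^{n+1}w)$ and $(u_0uu_0^n,w_0^nww_0)$. Using (\ref{pad}), we get
\begin{equation}\label{geom}
c_{n+1}c_{n-1}=c_n^2\qquad\hbox{for }n\geq1.
\end{equation}
Now put $U=(u_0uu_0)^p$, $U'=(uu_0^2)^p$ and $W=(w_0ww_0)^p$. Then
$$UW=(e\,uw\,e)^p\quad\hbox{and}\quad U'W=(uu_0w_0w\,e)^p,$$
so $\psi(U,W)=c_0^p$ and $\psi(U',W)=c_1^p$. These pairs have length $mp$, where $m=j+2p$. Comparing them with $(u_0^m,w_0^m)$ in (\ref{exchange}) gives
$$c_0^p=\psi(U,w_0^m)\psi(u_0^m,W)\quad\hbox{and}\quad c_1^p=\psi(U',w_0^m)\psi(u_0^m,W).$$
But $u_0U'=Uu_0$, so $\psi(U',w_0^m)=\psi(U,w_0^m)$ by (\ref{pad}). Hence $c_1^p=c_0^p$. If $c_0=0$, then all $c_n$ vanish by (\ref{geom}). If $c_0\neq0$, then (\ref{geom}) gives $c_p=c_0(c_1/c_0)^p=c_0$. This proves the claim.

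Let $v'=u_0^pv\in V_{k+p^2}$ and $\varphi'=\varphi w_0^p$. We have shown that $\varphi(bv)=\varphi'(bv')$ for all $b\in(\A\CC)_0$. By simplicity, a homogeneous element $b$ kills $v$ if and only if $\varphi(b'bv)=0$ for all $b'$ of the opposite degree, and likewise for $v'$. Thus $v$ and $v'$ have the same annihilator, and $bv\mapsto bv'$ is an automorphism of degree $p^2$.\qed

\begin{example}{\em
The growth hypothesis is needed. Let $\dim E=2$, and set $V_k=E^{\ot k}$ and $V_{-k}=(E^*)^{\ot k}$ for $k\geq0$. Let $E$ act by adding a factor on the left in degrees $\geq0$, and by contracting the left factor in degrees $<0$. Let $E^*$ act by adding a factor on the right in degrees $\leq0$, and by contracting the right factor in degrees $>0$. The two actions commute, and $V$ is a simple module over the product of the two free algebras.}
\end{example}

To apply Theorem \ref{period}, we need simple submodules. Suppose that every nonzero submodule of a quasifinite module $V\neq0$ meets $V_{[1,q]}$. Choose one whose intersection with $V_{[1,q]}$ has least dimension. That intersection generates a simple submodule.

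We will verify this condition by an {\em argument of bounded steps}: if a product of operators with degrees in $[-q,q]$ carries a vector of degree $\leq0$ to a nonzero vector of degree $>q$, or the other way around, then one of the intermediate vectors lies in $V_{[1,q]}$.

\begin{corollary}\label{source}
Let $V\neq0$ be quasifinite, let $\E\subseteq\End V$ be a finitely generated subalgebra, and let $\fc\subseteq\End V$ be a Lie algebra of finite growth that lies in negative degrees and commutes with $\E$. Assume that $V^\fc=0$ and that no nonzero $\E$-submodule is bounded above. Then $\E$ acts through a PI algebra on some nonzero $\E$-submodule of $V$.
\end{corollary}
\proof
Let $\CC=\langle\fc\rangle$. It grows subexponentially, because $U(\fc)$ does \cite{Sm}. Let $\E$ be generated in degrees $[-q,q]$. A nonzero $\E\CC$-submodule contains vectors of negative degree, since $V^\fc=0$. So it meets $V_{[1,q]}$, by bounded steps. Thus there is a simple $\E\CC$-submodule, and Theorem \ref{period} applies to it.\qed

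\section{One-Sided Ideals}\label{onesided}

We first record a well-known fact (cf.~\cite[Lemma 3.1]{AM}) and its consequences.

\begin{lemma}\label{gens}
Let $\g$ be a graded Lie algebra generated by $\g_{[-r,r]}$, where $r\geq1$. Then $\g_+$ is generated by $\g_{[1,r]}$. If $V$ is a two-sided simple $\g$-module, then

(i)\ \ no nonzero $\g_-$-submodule of $V$ is bounded below;

(ii)\ $V_{\leq k}=U(\g_-)V_{[k-r+1,k]}$ for every $k$.
\end{lemma}
\proof
Let $\fn_+$ and $\fn_-$ be generated by $\g_{[1,r]}$ and $\g_{[-r,-1]}$. The Jacobi identity and induction on the degree show that $\fn_-+\g_0+\fn_+$ is stable under $\ad\g_{[-r,r]}$, so it equals $\g$.

For homogeneous $v\neq0$ we have
$$V=U(\g_{\geq0})U(\g_-)v=U(\g_-)U(\g_{\geq0})v.$$
The first equality gives (i). The second gives (ii), by taking $\deg v>k$ and using bounded steps.\qed

\bigskip

For the rest of this section, $\g\subseteq\End V$ is a Lie algebra of finite growth generated by $\g_{[-r,r]}$, the module $V$ is simple and quasifinite, and {\em both $V$ and $\g$ are two-sided}.

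\begin{lemma}\label{noinv}
Let $\fa$ be an ideal of $\g$ that is not bounded below. Then no nonzero vector of $V$ is killed by $\fa_{\leq-m}$, for any $m\geq1$.
\end{lemma}
\proof
The vectors killed by $\fa_{\leq-m}$ for some $m$ form a submodule. Suppose it is all of $V$. Choose $m$ so that $\fc=\fa_{\leq-m}$ kills $V_{[1-r,0]}$. Since $[\g_-,\fc]\subseteq\fc$, Lemma \ref{gens}(ii) shows that $\fc$ kills $V_{\leq0}$. For $k\geq1$, the $\g_-$-submodule $\fc V_{\leq k}$ therefore equals $\fc V_{[1,k]}$. It is bounded below, because $V_{[1,k]}$ is killed by $\fa_{\leq-m'}$ for some $m'$. By Lemma \ref{gens}(i), it is zero. Hence $\fc=0$, a contradiction.\qed

\begin{proposition}\label{fgideal}
Suppose that $\g$ has an infinite-dimensional ideal $\fa$ that is bounded below and finitely generated as a Lie algebra. Then $V$ is of tensor type.
\end{proposition}
\proof
For large $m$, the algebra $\fc=\g_{\leq-m}$ commutes with the generators of $\fa$. Lemma \ref{noinv} gives $V^\fc=0$. Its mirror image shows that no nonzero $\fa$-submodule is bounded above. Now apply Corollary \ref{source} and Proposition \ref{PI} to $\langle\fa\rangle$.\qed

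\bigskip

A positively graded ideal need not be finitely generated, and its centralizer may be small. We treat it by approximation.

\begin{proposition}\label{positive}
Suppose that $\g$ has a nonzero ideal $\fa\subseteq\g_+$. Then $V$ is of tensor type.
\end{proposition}
\proof
Let $\fh=\fa+\g_-$. Since $V^\fa=0$, the algebra $\langle\fa\rangle$ is infinite-dimensional, and no nonzero $\fh$-submodule of $V$ is bounded above. By Lemma \ref{gens}(i) and bounded steps, each of them meets $V_{[1,r]}$. So $V$ has a simple $\fh$-submodule $P$. By Proposition \ref{PI}, it is enough to find a polynomial identity for $\langle\fa\rangle$ acting on $P$.

Let $\fa^n$ be the subalgebra generated by $\fa_{\leq n}$. It is normalized by $\g_-$ and centralized by $\fc^n=\g_{\leq-n}$. Thus $\fa^n$ and $\fc^n$ are commuting ideals of $\fh^n=\fa^n+\g_-$.

Fix $k$ with $P_k\neq0$. Let $Q^n$ be the quotient of $U(\fh^n)P_k$ by its largest $\fh^n$-submodule with zero component in degree $k$. By density, $Q^n$ is a simple $\fh^n$-module for large $n$. For each fixed $j$, density also gives
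\begin{equation}\label{approx}
Q^n_j=P_j\qquad\hbox{for all large }n.
\end{equation}
In particular, $\fa^n$ acts nontrivially on $Q^n$ for large $n$. Then $\fa^nQ^n=Q^n$ and $\fa^n$ has no invariants in $Q^n$. It follows that $Q^n$ is two-sided, and that none of its nonzero $\fa^n$-submodules is bounded above.

\smallskip

{\em Step 1: $\fc^n$ acts nontrivially on $Q^n$ for all large $n$.} Suppose that $\fc^n$ kills $Q^n$. The image $\fn$ of $\g_-$ is then finite-dimensional and nilpotent. The span of the elements of $\fn$ that act locally nilpotently on $Q^n$ is stable under $\exp(\ad x)$ for each such element $x$, so it is a subalgebra. If it were all of $\fn$, then $U(\g_-)v$ would be finite-dimensional by the Poincar\'e--Birkhoff--Witt theorem, and $Q^n=U(\fa^n)U(\g_-)v$ would be bounded below. So some member $z$ of a fixed homogeneous basis of $\g_{[-r,-1]}$ is not locally nilpotent on $Q^n$. It is bijective on $Q^n$ by Lemma \ref{bij}.

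If this happens for infinitely many $n$, we may use the same $z$ for infinitely many of them. By (\ref{approx}), $z$ is bijective on $P$. The multiplicities of $P$ and of these $Q^n$ are then periodic with period $-\deg z$, so (\ref{approx}) gives $Q^n=P$ for one such $n$. Thus $\fc^n$ kills $P$, contrary to Lemma \ref{noinv}.

\smallskip

{\em Step 2: $Q^n$ is periodic.} Fix a large $n$, write $Q=Q^n$, and let $\E$ be the image of $U(\fa^n)$ in $\End Q$. By Step 1, the ideal $\fc^n$ has no invariants in $Q$. We apply Corollary \ref{source} to $\E$, and then Proposition \ref{PI} to the $\fh^n$-module $Q$. As $\E$ is infinite-dimensional, it has a nonzero central element of positive degree. Take one of least positive degree. Since $\ad\g_-$ preserves both $\E_{>0}$ and the centre, this element commutes with $\g_-$. Hence $\End_{\fh^n}Q=\C[s^{\pm1}]$, with $\deg s=p>0$.

\smallskip

{\em Step 3: an identity independent of $n$.} The finite-dimensional $\fh^n$-module $M=Q/(s-1)Q$ is graded by $\Z/p\Z$, and $Q_j\cong M_{\ol{\jmath}}$. The shifts of $Q$ by $0,\ldots,p-1$ are pairwise non-isomorphic. By density, the projections onto the components of $M$ are given by elements of $U(\fh^n)$. So $M$ is simple as an ungraded module.

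The image of $\E$ in $\End_\C M$ is normalized by $\fh^n$. Derivations preserve its radical and kill its central idempotents, so it is a matrix algebra. We may therefore write $M=M'\ot M''$, with image $\End_\C(M')\ot1$. The operator of order dividing $p$ that defines the grading of $M$ normalizes this image. Hence we may take $M'$ and $M''$ to be graded by $\Z/p\Z$.

Each $x\in\g_-$ acts as $x'\ot1+1\ot x''$ for a unique pair $(x',x'')$ with $x'$ traceless. The map $x\mapsto x''$ is an irreducible representation of $\g_-$, compatible with the gradings. It is nontrivial, since $x'=0$ for $x\in\fc^n$. So each nonzero homogeneous vector of $M''$ has a nonzero image under one of $\g_{-1},\ldots,\g_{-r}$. Consequently, any $r$ consecutive integers include the degree of a nonzero component of $M''$. It follows that
$$\dim M'\leq\sum_{j=1}^r\dim M_{\ol{\jmath}}=\dim Q_{[1,r]}\leq h,\qquad\hbox{where }h=\dim V_{[1,r]}.$$

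Let $f$ be a multilinear identity of $h\times h$ matrices. It holds for $U(\fa^n)$ acting on $M$. It also holds on $Q^n$, because each $Q^n_j$ embeds in $M$. Since $f$ does not depend on $n$, (\ref{approx}) shows that it holds for $\langle\fa\rangle$ acting on $P$.\qed

\section{Classification of Two-Sided Modules}\label{classification}

We will use three known classification theorems. The {\em Witt algebra} is $\Der\C[s^{\pm1}]$, with basis $L_n=s^{n+1}\,d/ds$.

\smallskip

(A)\ \ (Mathieu \cite{M2}.) A nonabelian graded-simple Lie algebra of finite growth is a finite-dimensional simple Lie algebra, an algebra of Cartan type, a twisted or untwisted loop algebra, or the Witt algebra. All of these are finitely generated, and those of Cartan type are bounded on one side.

(B)\ \ (Mathieu \cite{M1}.) Consider a simple Virasoro module with finite-dimensional weight spaces that has no highest or lowest weight. The centre acts trivially on it. It is either $\C[s^{\pm1}]$ with $L_ns^k=(k+a+bn)s^{k+n}$ for some $a,b\in\C$, or $\C[s^{\pm1}]/\C$ with the natural action.

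(C)\ \ (Chari, Pressley \cite{C,CP1,CP2}.) Consider a simple integrable module with finite-dimensional weight spaces over an affine Kac--Moody algebra. If it has no highest or lowest weight, then it embeds in a loop module $M\ot\C[t^{\pm1}]$, where $M$ is finite-dimensional and the derived algebra acts $\C[t^{\pm1}]$-linearly.

\begin{theorem}\label{main}
Let $\g$ be a finitely generated graded Lie algebra of finite growth, and let $V$ be a graded-simple quasifinite $\g$-module that is neither bounded above nor bounded below. Then there are a finite-dimensional graded space $F$ and a ring $R=\C[s^{\pm1}]$ with $\deg s=p>0$ such that one of the following holds.

(i)\ \ $V\cong R\ot F$, and $\g$ acts by differential operators with coefficients in $R\ot\End F$.

(ii)\ $V\cong(R/\C)\ot F$, and $\g$ acts through $\Der R\oplus\mathfrak{gl}(F)$.

\noindent
In particular, $\dim V_{k+p}=\dim V_k$ for all but finitely many $k$. If the image of $\g$ in $\End V$ is two-sided, then the operators in (i) can be taken of the form $a\,d/ds+B$, with $a\in R$ and $B\in R\ot\End F$.
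\end{theorem}
\proof
Replace $\g$ by the sum of its image in $\End V$, the scalars, and $\C d$, where $d$ acts on $V_k$ as $k$. Choose $r$ so that $\g_{[-r,r]}$ generates $\g$.

Suppose first that $\g$ is bounded below. If all homogeneous elements of the finite-dimensional algebra $\g_-$ were locally nilpotent on $V$, then each $U(\g_-)v$ would be finite-dimensional, contrary to Lemma \ref{gens}(i). By Lemma \ref{bij}, some homogeneous $z\in\g_-$ is bijective. Put $s=z^{-1}$, so that $V\cong R\ot F$. Each element of $\g$ is killed by a power of $\ad z$, and is therefore a differential operator. Thus (i) holds. The case where $\g$ is bounded above is symmetric.

From now on, $\g$ is two-sided. If $V$ is of tensor type, then $V\cong R\ot F$, and for $x\in\g$ the operator $x-[x,s]\,d/ds$ is $R$-linear. So it is enough to show that $V$ is of tensor type or satisfies (ii). We use induction on $\dim\g_0$.

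By Proposition \ref{positive}, we may assume that no nonzero ideal lies in $\g_+$ or $\g_-$. Let $\fa$ be an ideal properly containing $\C$. If $\fa_{[-r,r]}$ were $\C$, then $\fa_{>r}$ and $\fa_{<-r}$ would be ideals of $\g$, and hence zero. So $\fa_{[-r,r]}\neq\C$. Choose $\fa$ with $\dim\fa_{[-r,r]}$ least, and let $\fm$ be the ideal generated by $\fa_{[-r,r]}$. Then $\ol\fm=\fm/\C$ is a minimal ideal of $\g/\C$. By Theorem \ref{minimal} of the appendix and (A), one of the following five cases occurs.

\smallskip

{\em Case 1: $\ol\fm$ is abelian.} If $\fm$ is abelian, apply Lemma \ref{comm} to $\langle\fm\rangle$. Otherwise the centre of $\fm$ is $\C$, by minimality, and the bracket is a nondegenerate form on $\ol\fm$. Choose homogeneous $x,z\in\fm$ with $[x,z]=1$. By Lemma \ref{bij}(ii), $z$ is bijective of nonzero degree.

If $\dim\ol\fm>2$, there are $x',z'\in\fm$ commuting with $z$ such that $[x',z']=1$. This is impossible for matrices over $\C[z^{\pm1}]$. So $\fm$ is finite-dimensional, and its centralizer $\fb$ is an infinite-dimensional ideal. As $\fb$ commutes with $z$, Proposition \ref{PI} applies to $\langle\fb\rangle$, and $V$ is of tensor type.

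\smallskip

{\em Case 2: $\ol\fm$ is finite-dimensional and simple.} Then $\g=\fs\oplus\fb$, where $\fs=[\fm,\fm]$ is simple and $\fb$ is its centralizer. If $\fs$ contains a bijective homogeneous element of nonzero degree, we finish as in Case 1.

Otherwise, by Lemma \ref{bij}, the homogeneous elements of $\fs_\pm$ are locally nilpotent. Then $U(\fs)v=U(\fs_-)U(\fs_0)U(\fs_+)v$ is finite-dimensional for each $v$. By Proposition \ref{PI}, we may assume that $\langle\fs\rangle$ is a matrix algebra. Then $V\cong V'\ot F'$, where $F'$ is a finite-dimensional simple $\fs$-module and $V'$ is a faithful two-sided simple quasifinite $\fb$-module. The algebra $\fb\cong\g/\fs$ is finitely generated and two-sided. It contains the scalars and the degree operator of $V'$, and $\dim\fb_0<\dim\g_0$. The conclusion holds for $V'$ by induction, and hence for $V$.

\smallskip

{\em Case 3: $\ol\fm$ is infinite-dimensional, finitely generated, and bounded on one side.} Here $V$ is of tensor type by Proposition \ref{fgideal}.

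\smallskip

In the last two cases, $\fm$ is finitely generated and two-sided. By Lemma \ref{noinv} and its mirror image, every nonzero $\fm$-submodule of $V$ is two-sided. By bounded steps, $V$ has a simple $\fm$-submodule $P$. Put $\fm'=[\fm,\fm]$, so that $\fm=\fm'+\C$.

\smallskip

{\em Case 4: $\ol\fm$ is the Witt algebra.} Its derivations are inner, and its only $\ad$-diagonalizable elements are the multiples of $L_0$. So we may assume that $\deg L_n=pn$ with $p>0$. The algebra $\fm'$ is a quotient of the Virasoro algebra. The operator $d-pL_0$ commutes with $\fm'$, so it is a scalar on $P$. Thus $P$ is one of the modules in (B).

We have $\g=\fm'+\fb$, where $\fb=\{x\in\g\ |\ [x,\fm]\subseteq\C\}$ commutes with $\fm'$. Hence $V=U(\fb)P\cong P\ot F$, where $F=\Hom_{\fm'}(P,V)$ is a graded $\fb$-module. The support of $P$ is a residue class modulo $p$ with at most one point removed. Since $V$ is quasifinite, $F$ must be finite-dimensional. So $V$ is of tensor type or satisfies (ii).

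\smallskip

{\em Case 5: $\ol\fm$ is a loop algebra.} Let $\fk$ be the corresponding affine Kac--Moody algebra, so that $\fm'$ is a quotient of $[\fk,\fk]$. The centroid of $\ol\fm$ is a graded ring of Laurent polynomials, whose generator has nonzero degree. So the derivation $\ad d$ differs from a nonzero multiple of the standard degree derivation by a derivation that is linear over the centroid, and hence inner. Thus the grading is given by an $\ad$-diagonalizable element of $\fk$ outside $[\fk,\fk]$. By the conjugacy theorem of Peterson and Kac \cite{PK}, we may assume that this element lies in the standard Cartan subalgebra. Letting it act as $d$, we make $P$ a simple weight $\fk$-module with finite-dimensional weight spaces.

We claim that $P$ is integrable. Let $z$ be a root vector for a real root $\alpha$, and suppose that $z$ is not locally nilpotent on $P$. Then $\deg z\neq0$, since each $P_k$ has finitely many weights, and $z$ is bijective by Lemma \ref{bij}. So the weights of $P$ lie in finitely many cosets of $\Z\alpha$. If $\delta$ is the basic imaginary root, then $\alpha+n\delta$ is not a difference of two weights for large $n$. The kernel of the action therefore contains a real root vector, and hence contains $[\fk,\fk]$. This is absurd, and the claim follows.

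By Lemma \ref{noinv} and its mirror image, $P$ has no highest or lowest weight vector. By (C), the algebra $\langle\fm\rangle$ acts on $P$ through a PI algebra. So $V$ is of tensor type by Proposition \ref{PI}.\qed

\bigskip

We now relate these modules to finite-dimensional ones. Let $\widetilde\g=\g\rtimes\C d$, where $d$ is the degree derivation. Consider a graded homomorphism $\pi:\widetilde\g\rightarrow\Der\C[t^{\pm1}]$ with $\deg t=1$ and $\pi(d)=t\,d/dt$. Define a linear form $c$ on $\widetilde\g$ by
$$\pi(x)=c(x)\,t^{j+1}\,d/dt\qquad\hbox{for }x\in\widetilde\g_j.$$
Then $\g^\pi=\ker c$ is the ungraded subalgebra of elements whose vector fields vanish at $t=1$. For a finite-dimensional $\g^\pi$-module $M$, a direct computation shows that the formula
\begin{equation}\label{T}
x(m\ot t^k)=\big((x-c(x)d)m+k\,c(x)m\big)\ot t^{k+j},\qquad x\in\widetilde\g_j,
\end{equation}
makes $T(\pi,M)=M\ot\C[t^{\pm1}]$ a graded $\widetilde\g$-module.

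\begin{corollary}\label{tensor}
In Theorem \ref{main}, suppose that the image of $\g$ is two-sided. Then $V$ is a subquotient of $T(\pi,M)$, for some $\pi$ and some finite-dimensional simple $\g^\pi$-module $M$. In case (i), $V$ is a submodule:
$$V\cong\bigoplus_{k\in\Z}M_k\ot t^k,\qquad\hbox{where }M_{k+p}=M_k\hbox{ and }\sum_kM_k=M.$$
\end{corollary}
\proof
In both cases $\widetilde\g$ acts on $W=R\ot F$ by operators $a\,d/ds+B$. Let $\pi$ be the vector field part, written in the variable $t$ with $s=t^p$. Then $\g^\pi$ preserves $(s-1)W$. For any quotient $M$ of the $\g^\pi$-module $W/(s-1)W$, formula (\ref{T}) shows that
$$W\rightarrow T(\pi,M),\qquad w\mapsto\ol w\ot t^k\quad(w\in W_k),$$
is a homomorphism.

In case (i), take $M$ to be a simple quotient, and let $M_k$ be the image of $W_k$. The homomorphism is injective because $W=V$ is simple. In case (ii), take $M=W/(s-1)W$. The homomorphism is again injective, so $V$ is a subquotient of $T(\pi,M)$. Since $T(\pi,\cdot)$ is exact, we may replace $M$ by one of its composition factors.\qed

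\bigskip

When $\pi(\g)=0$, we have $\g^\pi=\g$. The spaces $M_k$ then form a thin covering of the simple $\g$-module $M$, and $V$ is the graded module attached to this covering \cite[Thm.~1.4]{BL}. So the only ingredient needed beyond thin coverings is the homomorphism $\pi$ to the Witt algebra.

\begin{example}{\em
Operators of higher order do occur when the image of $\g$ is not two-sided. Let $\partial=d/ds$, and let $\g$ be spanned by $1,s,\partial,s^2,s\partial,\partial^2$, acting on $s^{1/2}\C[s^{\pm1}]$. This module is simple and two-sided, but it is not of tensor type. Indeed, any homomorphism from $\g$ to a Witt algebra kills $s$ and $\partial$, and the relation $[\partial,s]=1$ has no solution in matrices over a commutative $\C$-algebra.}
\end{example}

\begin{remark}{\em
The growth hypothesis in Theorem \ref{main} cannot be dropped. A simple Kac--Moody algebra of indefinite type, with its principal grading, is a two-sided simple quasifinite module over itself with unbounded multiplicities. We do not know whether finite generation can be dropped.}
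\end{remark}

\section{Application to multiloop Lie algebras}

The graded components of a multiloop algebra are infinite-dimensional, so Theorem \ref{main} does not apply to it directly. The following lemma shows that, on a two-sided module, the vanishing of an ideal can be tested on finitely many components.

\begin{lemma}\label{spread}
Let $\fL$ be a graded Lie algebra generated by $\fL_{[-r,r]}$, let $V$ be a two-sided simple $\fL$-module, let $\fa$ be an ideal, and let $q\geq r$. Suppose that $\fa_{l-k}V_k=0$ whenever $|k|,|l|\leq2q$. Then $\fa_{[-q,q]}V=0$.
\end{lemma}
\proof
Call $(l,k)$ {\em null} if $\fa_{l-k}V_k=0$. We show by induction on $|l+k|$ that every pair with $|l-k|\leq q$ is null. This is given for $|l+k|\leq2q$. By symmetry, we may assume that $l+k>2q$. Let $x\in\fa_{l-k}$ and $1\leq i\leq r$.

If $l\geq k$, then $(l-i,k)$ and $(l-i,k-i)$ are null. So $yx=[y,x]+xy$ kills $V_k$ for all $y\in\fL_{-i}$. Thus $\fL_-$ kills $xV_k$, and $xV_k=0$ by Lemma \ref{gens}(i).

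If $l<k$, then $(l,k-i)$ and $(l-i,k-i)$ are null. So $xy=[x,y]+yx$ kills $V_{k-i}$ for all $y\in\fL_i$. But $V_k=\sum_{i=1}^r\fL_iV_{k-i}$, by the mirror image of Lemma \ref{gens}(ii).\qed

\begin{theorem}\label{multiloop}
Let $A$ be a commutative $\C$-algebra, placed in degree zero, and let $\fL$ be a graded Lie algebra over $A$. Assume that $\fL$ is finitely generated as a Lie algebra over $A$, and that the number of generators of the $A$-module $\fL_j$ is bounded by a polynomial in $|j|$. Let $V$ be a two-sided graded-simple quasifinite module over the complex Lie algebra $\fL$.

Then $I[\fL,\fL]$ kills $V$ for some ideal $I$ of finite codimension in $A$, and the conclusions of Theorem \ref{main} and Corollary \ref{tensor} hold for $V$.
\end{theorem}
\proof
Let $x_1,\ldots,x_n$ be homogeneous generators over $A$, with degrees in $[-r,r]$. Then $\fL_{[-r,r]}$ generates $\fL$ over $\C$. Each component of $[\fL,\fL]=\sum_i[x_i,\fL]$ is generated as an $A$-module by finitely many brackets of homogeneous elements.

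Fix homogeneous $x,y\in\fL$ and $k\in\Z$. The elements $a\in A$ for which $ax$ kills both $V_k$ and $V_{k+\deg y}$ form a subspace of finite codimension. For such $a$ and any $b\in A$, the element $ab[x,y]=[ax,by]$ kills $V_k$. Taking a finite intersection of ideals, we find an ideal $I$ of finite codimension such that $\fa=I[\fL,\fL]$ satisfies the hypothesis of Lemma \ref{spread} with $q=2r$. The ideal $\fa$ is generated by the spaces $I[x_i,x_j]\subseteq\fa_{[-2r,2r]}$. Hence $\fa V=0$.

It follows that $I\fL$ acts by endomorphisms of the module $V$. By Schur's Lemma, its image has components of dimension at most one. Since $\fL/I\fL$ has finite growth, so does the image of $\fL$ in $\End V$. This image is generated in degrees $[-r,r]$, so it is finitely generated, and Theorem \ref{main} applies to it.\qed

\bigskip

Let $\g$ be a finitely generated graded Lie algebra of finite growth. Theorem \ref{multiloop} applies to the map algebra $\g\ot A$, for every commutative algebra $A$.

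Suppose also that $\g$ has a compatible grading by a finite abelian group $G$, and let $\ba\mapsto\ol\ba$ be an epimorphism $\Z^N\rightarrow G$. The multiloop algebra
$$\bigoplus_{\ba\in\Z^N}\g_{\ol\ba}\ot{\bf t}^\ba,$$
with the $\Z$-grading inherited from $\g$, satisfies the hypotheses over $A=\C[{\bf t}^\ba\ |\ \ol\ba=0]$. Thus every graded-simple quasifinite module over any of these algebras is a highest weight module, a lowest weight module, or one of the uniformly bounded modules of Theorem \ref{main}.

\appendix
\section{Appendix}

Here we prove the result on minimal ideals used in Theorem \ref{main}. It is a graded analogue of theorems of Guillemin \cite{G} and Block \cite{B}, and the filtration in the proof is the standard one from that theory.

\begin{theorem}\label{minimal}
Let $\g$ be a finitely generated graded Lie algebra of finite growth, and let $\fm$ be a nonabelian minimal ideal of $\g$. Then $\fm$ is a graded-simple Lie algebra, or $\fm$ is infinite-dimensional, finitely generated, and bounded on one side.
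\end{theorem}
\proof
The algebra $\fm$ is perfect. Choose $r$ so that $\g_{[-r,r]}$ generates $\g$ and $\fm_{[-r,r]}\neq0$. Then choose $q\geq r$ with $\fm_{[-r,r]}\subseteq[\fm_{[-q,q]},\fm_{[-q,q]}]$. For the adjoint action, $\fm=U(\g_+)U(\g_{\leq0})\fm_{[-r,r]}$. By Lemma \ref{gens} and bounded steps,
$$\fm_k\subseteq U(\g_+)\fm_{[1,r]}\subseteq[\fm_{\geq-q},\fm_{\geq-q}]\qquad\hbox{for }k>r.$$
In a homogeneous bracket of degree $k$ on the right, either one factor has degree in $[-q,q]$, or both have degree strictly between $q$ and $k$. By induction and symmetry, $\fm$ is generated as an ideal of itself by the finite-dimensional space $\fm_{[-q,q]}$. So $\fm$ has a maximal ideal $\fn$, and $\fs=\fm/\fn$ is graded-simple and perfect.

Let $\fp=\{x\in\g\ |\ [x,\fn]\subseteq\fn\}$. If $\fp=\g$, then $\fn=0$ and we are done. Assume that $\fp\neq\g$. Put $F^0=\fm$, $F^1=\fn$, and
$$F^{i+1}=\{u\in F^i\ |\ [\g,u]\subseteq F^i\}\qquad\hbox{for }i\geq1.$$
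By induction, $[\fp,F^i]\subseteq F^i$ and $[F^i,F^j]\subseteq F^{i+j}$. By minimality, $\bigcap_iF^i=0$. The rule
$$u\longmapsto\big(x_1\cdots x_i\mapsto[x_1,[\ldots,[x_i,u]]]+\fn\big)$$
embeds $F^i/F^{i+1}$ in $\Hom(S^i(\g/\fp),\fs)$. Restricting to a finite-dimensional graded subspace $X\subseteq\g/\fp$, we obtain a degree-preserving homomorphism of Lie algebras
$$\rho_X:\ \gr\fm\longrightarrow\fs\ot S(X^*).$$
Its image contains $\fs\ot1$. The image $Y$ of $F^1/F^2$ is an $\fs$-submodule of $\fs\ot X^*$. By the definition of $\fp$, no nonzero element of $X$ is killed by all of $Y$. If $Y=\fs\ot X^*$, then $\rho_X$ is onto, because $\fs$ is perfect.

This is certainly the case when $\dim X=1$. Then $\fs\ot S(X^*)$ is quasifinite, so $X$ has nonzero degree and $\fs$ is bounded on one side. By Schur's Lemma, $\End_\fs\fs=\C$. For general $X$, every submodule of $\fs\ot X^*$ therefore has the form $\fs\ot X'$ with $X'\subseteq X^*$. So $Y=\fs\ot X^*$, and $\rho_X$ is always onto.

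Since $\fm$ is quasifinite, all degrees in $X$ have the same sign. Since $\fm$ has finite growth, $\dim X$ is bounded. We may thus take $X=\g/\fp$, and then
$$\gr\fm\cong\fs\ot S(X^*).$$
This algebra is infinite-dimensional and bounded on one side. It is finitely generated, because $\fs$ is finitely generated by (A). The filtration is finite on each $\fm_k$, so $\fm$ has the same properties.\qed

\end{document}
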